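\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\RR{\mathcal{R}}
\def\EE{\mathcal{E}}
\def\DD{\mathcal{D}}
\def\WW{\mathcal{W}}
\def\NN{\mathcal{N}}
\def\II{\mathcal{I}}
\def\CC{\mathcal{C}}
\def\cA{\mathcal{A}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cc}[1]{\mathrm{Cap}\left(#1\right)}

\begin{document}
\title{\bf Random walk penalised by the capacity of its range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
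We consider a simple random walk on $\Z^d$, $d\ge3$, conditioned to avoid an independent random interlacement up to time $n$. This amounts to penalising the walk by the capacity of its range. We prove that the range folds into a ball with radius of order $n^{1/d}$. We also obtain the Donsker--Varadhan asymptotics of the partition function together with its second term, which we identify exactly for $d\ge4$ and up to constants for $d=3$.
\newline\newline
\emph{Keywords and phrases.} Capacity, range, random interlacements, confinement, boundary layer.
\newline
MSC 2010 \emph{subject classifications.} Primary 60F10, 60G50, 60K37.
\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is a transient random walk which pays for the capacity of its range. Let $\{S_k\}_{k\ge0}$ be a simple random walk on $\Z^d$, with $d\ge3$, and let $\RR_n=\{S_0,\dots,S_n\}$. For a finite set $A$, we call $T_A$ and $T_A^+$ the hitting and return times of $A$, and we set
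\[
e_A(x)=\1(x\in A)\,\bP_x(T_A^+=\infty),\qquad \cc{A}=\sum_x e_A(x).
\]
We fix $u>0$ once and for all, and define
\[
Z_n=\bE\big[e^{-u\cc{\RR_n}}\big],\qquad d\Q_n=Z_n^{-1}\,e^{-u\cc{\RR_n}}\,d\bP .
\]
Sznitman's random interlacement $\II$ at level $u$ misses a finite set $A$ with probability $e^{-u\cc A}$, see~\cite{S10}. Thus $Z_n$ is the annealed probability that the walk avoids $\II$ up to time $n$, and $\Q_n$ is its law given that it does so.

The typical behaviour of $\cc{\RR_n}$ is by now well understood. By the results of Jain and Orey~\cite{JO} and of Asselah, Schapira and Sousi~\cite{ASS}, there are positive constants $\alpha_d$ such that
\begin{equation}\label{eq:mean}
\bE[\cc{\RR_n}]\sim\alpha_d\,n\quad(d\ge5),\qquad \bE[\cc{\RR_n}]\sim\frac{\pi^2}{8}\,\frac n{\log n}\quad(d=4).
\end{equation}
Limit laws were obtained in~\cite{ASS} for $d\ge6$, and in~\cite{Sch,ASS4,Chang} for $d=5,4,3$. Downward deviations are studied in~\cite{AS,AO,AP}, and laws of the iterated logarithm in~\cite{DO}. The measure $\Q_n$ was proposed by Asselah and Schapira~\cite{AS} as a model for a polymer in a melt. Their estimates concern intensities of order $n^{-2/(d-2)}$, for which the capacity remains of order $n$.

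When capacity is replaced by volume, one gets the classical problem of a walk among Bernoulli traps. Its free energy was computed by Donsker and Varadhan~\cite{DV}. Confinement in a ball was proved by Sznitman~\cite{S91} and Bolthausen~\cite{Bol} in the plane, and in higher dimensions by Povel~\cite{Pov}, by Ding, Fukushima, Sun and Xu~\cite{DFSX}, and by Berestycki and Cerf~\cite{BC}. Bouchot~\cite{Bou} raised the corresponding questions for the capacity, and noted that no result was available. One difficulty is that the relevant ball has volume of order $n$, so that the walk cannot be expected to cover it.

We answer these questions in every dimension $d\ge3$. Let $\lambda_d$ be the principal Dirichlet eigenvalue of $-\frac1{2d}\Delta$ in the unit ball, and let $\Phi_1\ge0$ be the eigenfunction with $\int\Phi_1^2=1$. Let $\omega$ be the area of the unit sphere and $c_d=(d-2)\omega/(2d)$, so that a large ball of radius $r$ has capacity about $c_dr^{d-2}$. The function $r\mapsto n\lambda_dr^{-2}+uc_dr^{d-2}$ is minimal at $r=\rho$, where it equals $\frac d2uK$, with
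\[
\rho=\rho_n=\Big(\frac{2\lambda_d\,n}{(d-2)c_d\,u}\Big)^{1/d},\qquad K=K_n=c_d\,\rho^{d-2}.
\]
We further define
\begin{equation}\label{eq:tau}
\tau=\tau_n=\Big(\frac{(d-2)^2}{2d\,u\,\gamma\,\rho^2}\Big)^{1/4},\qquad\text{where}\qquad
\gamma=\begin{cases}\alpha_d&\text{if }d\ge5,\\ \pi^2/(8\log\rho)&\text{if }d=4,\\ \rho^{-2/3}&\text{if }d=3,\end{cases}
\end{equation}
and the universal constant
\begin{equation}\label{eq:kappa}
\kappa=\sup\Big\{2f(l)+2g(0)-l-\int_0^l\big(f'^2+g'^2+f^2g^2\big)\Big\}.
\end{equation}
The supremum is over $l>0$ and nonnegative $f,g\in H^1(0,l)$ with $f(0)=g(l)=0$. We will see that $5/4<\kappa<\infty$.

\begin{theorem}\label{thm:free}
For all $d\ge4$, as $n\to\infty$,
\[
\log Z_n=-\frac d2\,uK_n+(\kappa+o(1))\,uK_n\tau_n .
\]
For $d=3$ and $n$ large, $\ \log Z_n+\frac32\,uK_n\asymp K_n\tau_n$.
\end{theorem}

The first term has order $n^{(d-2)/d}$. The second one has order
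\[
n^{2/9}\quad(d=3),\qquad n^{3/8}(\log n)^{1/4}\quad(d=4),\qquad n^{(2d-5)/(2d)}\quad(d\ge5).
\]
It was observed in~\cite{ASS} that the capacity of the range in dimension $d$ behaves like its volume in dimension $d-2$. The first term obeys this rule. The second one is larger than the surface correction predicted for the volume by Lubensky~\cite{Lub}, which the rule would turn into $n^{(d-3)/d}$.

Our second result describes the path.

\begin{theorem}\label{thm:ball}
For all $d\ge3$ there is $\epsilon>0$ such that the following holds with $\Q_n$-probability tending to one. There exists $z\in\Z^d$ such that the Hausdorff distance between $\RR_n$ and the Euclidean ball $B(z,\rho)$ is at most $\rho^{1-\epsilon}$, and for all $1$-Lipschitz functions $F$,
\begin{equation}\label{eq:profile}
\Big|\frac1n\sum_{k<n}F\Big(\frac{S_k-z}{\rho}\Big)-\int F\,\Phi_1^2\Big|\le\rho^{-\epsilon}.
\end{equation}
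\end{theorem}

Both proofs start from an identity which splits the capacity into a smooth part and a local part. Let $P$ be the transition operator of the walk, let $h_A(x)=\bP_x(T_A=\infty)$, and let $\EE(f)=\frac1{2d}\sum(f(x)-f(y))^2$, the sum being over the edges of $\Z^d$.

\begin{proposition}\label{prop:dec}
Let $A\subset\Z^d$ be finite and nonempty, and let $\ell\ge1$. Define
\[
\xi_A=(\ell^{-2}+I-P)^{-1}e_A\qquad\text{and}\qquad\psi_A=h_A+\xi_A .
\]
Then $\xi_A=\psi_A$ on $A$, and
\begin{equation}\label{eq:dec}
\cc A=\EE(\psi_A)+\EE(\xi_A)+2\ell^{-2}\|\xi_A\|_2^2 .
\end{equation}
Moreover, for a constant $C=C(d)$ and all $x,y$,
\begin{equation}\label{eq:lip}
\psi_A(y)\le e^{C|x-y|/\ell}\,\psi_A(x).
\end{equation}
\end{proposition}

For $A=\RR_n$, we show that the terms involving $\xi_A$ cost the walk about $u\gamma\,\psi_A(S_k)^2$ per step. If the local times have profile $uU^2$ and $\psi_A$ is close to $V$, the total cost is then
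\[
u\Big(\EE(U)+\EE(V)+u\gamma\sum_xU(x)^2V(x)^2\Big).
\]
The optimal $U$ and $V$ overlap in a spherical shell with width of order $\rho\tau$, and this shell produces the second term. In dimensions three and four, a plain union bound over the coarse versions of $\psi_A$ is too wasteful to see it. We remove the loss by a multiscale count, whose entropy is paid for by the energy itself.

Several ingredients come from elsewhere. The above cost is the energy of a two-component Bose--Einstein condensate. The system $f''=fg^2$, $g''=gf^2$ behind~\eqref{eq:kappa} was studied by Berestycki, Lin, Wei and Zhao~\cite{BLWZ}, and its effect on the energy by Aftalion and Sourdis~\cite{AfS}. That a sparse obstacle acts as a potential is the ``strange term'' of Cioranescu and Murat~\cite{CM}. The identity~\eqref{eq:dec} and Lemma~\ref{lem:upcap} are in the spirit of Dyson's bounds for dilute gases~\cite{Dys,LSS}. The step which passes from the interlacement to the path in Theorem~\ref{thm:ball} follows~\cite{Pov,DFSX}.

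We prove Proposition~\ref{prop:dec} and its consequences in Section~\ref{sec:dec}, and solve the variational problem in Section~\ref{sec:var}. The lower and upper bounds of Theorem~\ref{thm:free} occupy Sections~\ref{sec:low} and~\ref{sec:up}. Section~\ref{sec:ball} contains the proof of Theorem~\ref{thm:ball}, and Section~\ref{sec:open} lists some problems that we leave open.

\textbf{Notation:}
We write $b=d-2$, $G$ for Green's kernel, and $[x]$ for the integer part. Constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, may depend on $d$ and $u$. Further dependence is shown by subscripts, and $n$ is always large once all other parameters are fixed. For $f:\Z^d\to\R$, we let $\bar f$ be the extension to $\R^d$ which is affine on each simplex $x+\{1\ge y_{\pi(1)}\ge\dots\ge y_{\pi(d)}\ge0\}$, where $x\in\Z^d$ and $\pi$ is a permutation. One has
\begin{equation}\label{eq:interp}
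\frac1{2d}\int|\nabla\bar f|^2=\EE(f),\qquad\int\big(\bar f(y)-f([y])\big)^2dy\lesssim\EE(f),\qquad 0\le\|f\|_2^2-\int\bar f^2\lesssim\EE(f),
\end{equation}
the last bound being for $f\in\ell^2$. We use freely the standard estimates on $G$, harmonic functions and harmonic measure from~\cite[Chapters 1 and 2]{Law}. We also use Dirichlet's principle: $\cc A=\EE(h_A)\le\EE(f)$ whenever $f\ge1$ on $A$ and $f$ tends to $0$ at infinity.

\section{A two-scale decomposition for capacities}\label{sec:dec}

\begin{lemma}\label{lem:grad}
Let $0<\epsilon\le1$, and let $F:\Z^d\to(0,\infty)$ satisfy $|PF-F|\le\epsilon F$. Then $\log F$ is $C\sqrt\epsilon$-Lipschitz.
\end{lemma}

\begin{proof}[\bf Proof]
Let $\theta$ be the supremum of $\log(F(y)/F(x))$ over neighbours $x,y$. Then $\theta\le\log(4d)$, and we may assume $\theta>0$. Let $R$ be a large constant and $r=R/\theta$. Fix neighbours $x,y$, and set $B=B(x,r)$ and $F_1=G(\1_B(F-PF))$. Since $F\le C_RF(x)$ on $B$, the bounds on $G$ and its gradient give
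\[
\|F_1\|_\infty\le C_R\,\epsilon r^2F(x)\qquad\text{and}\qquad|F_1(y)-F_1(x)|\le C_R\,\epsilon rF(x).
\]
The function $H=F-F_1+\|F_1\|_\infty$ is positive and harmonic in $B$. By Harnack's inequality and the difference estimate, $|H(y)-H(x)|\le CH(x)/r$, with $C$ independent of $R$. Hence $F(y)/F(x)-1\le C/r+C_R\,\epsilon r$. Taking the supremum gives $\theta\le C\theta/R+C_R\,\epsilon/\theta$, and we conclude by choosing $R\ge2C$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:dec}]
We drop the index $A$. The function $h$ vanishes on $A$, and we have $(I-P)h=-e$ and $(I-P)\xi=e-\ell^{-2}\xi$. Therefore
\begin{equation}\label{eq:psi}
P\psi-\psi=\ell^{-2}\xi,\qquad\sum_x\xi(x)=\ell^2\cc A,\qquad0<\xi\le\psi\le1,
\end{equation}
where $\psi\le1$ holds because $\psi$ is subharmonic and tends to $1$ at infinity. In particular $\EE(\psi,\xi)=-\ell^{-2}\|\xi\|_2^2$, and expanding $\cc A=\EE(\psi-\xi)$ gives~\eqref{eq:dec}. Finally \eqref{eq:lip} follows from~\eqref{eq:psi} and Lemma~\ref{lem:grad}.
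\end{proof}

From now on $\ell$ is an integer, and a \emph{block} is a cube $\ell x+\{0,\dots,\ell-1\}^d$ with $x\in\Z^d$. Set
\[
q_A(x)=\bE_x\big[(1+\ell^{-2})^{-T_A}\big].
\]
Given $M\ge2$, a block is \emph{dense} for $A$ if $q_A>M^{-3}$ on more than $M^{-2d}\ell^d$ of its sites. This property is increasing in $A$.

\begin{lemma}\label{lem:count}
Let $0<t\le1/2$ and $0<\Delta\le1$.

\noindent{\rm(i)} Consider a family of cubes of side at least $\ell$, such that each site lies in at most $5^d$ of them. The number of these cubes which meet both $\{\psi_A\ge t\}$ and $\{\psi_A\le(1-\Delta)t\}$ is at most $C\Delta^{-d}\cc A/(t\ell^{d-2})$.

\noindent{\rm(ii)} At most $C_M\cc A/(t\ell^{d-2})$ dense blocks meet $\{\psi_A\ge t\}$.
\end{lemma}

\begin{proof}[\bf Proof]
(i) The function $t-\psi\wedge t$ has finite support, so that by~\eqref{eq:psi},
\[
\EE(\psi\wedge t)\le\EE(\psi,\psi\wedge t-t)=\ell^{-2}\sum\xi\cdot(t-\psi\wedge t)\le t\,\cc A .
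\]
By~\eqref{eq:lip}, $\psi\wedge t$ is $Ct/\ell$-Lipschitz. A cube as in the statement thus contains two sets, with at least $c(\Delta\ell)^d$ sites each, on which the values of $\psi\wedge t$ are $\Delta t/2$ apart. The Sobolev--Poincar\'e inequality with exponent $2d/(d-2)$ holds in cubes with a constant independent of their size. It shows that the edges of our cube contribute at least $c(\Delta t)^2(\Delta\ell)^{d-2}$ to $\EE(\psi\wedge t)$, and (i) follows.

(ii) Since $P\xi=(1+\ell^{-2})\xi$ off $A$ and $\xi=\psi$ on $A$, we have
\[
\xi(x)=\bE_x\big[(1+\ell^{-2})^{-T_A}\,\psi(S_{T_A})\big].
\]
For $R=R(M)$ large, the paths with $|S_{T_A}-x|>R\ell$ contribute at most $M^{-3}/2$ to $q_A(x)$. So $q_A(x)>M^{-3}$ implies $\xi(x)\ge c_M\psi(x)$, by~\eqref{eq:lip}. Each block in the statement therefore contributes at least $c_Mt\ell^d$ to $\sum\xi=\ell^2\cc A$.
\end{proof}

We also need an inequality in the opposite direction to~\eqref{eq:dec}.

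\begin{lemma}\label{lem:upcap}
Let $V\ge0$ tend to $1$ at infinity, with $\EE(V)<\infty$, and let $0<\eta<1/2$. For a finite set $A$, let $\varrho(A)=C(1+\mathrm{diam}\,A)/\eta$, let $A^+$ be the $\varrho(A)$-neighbourhood of $A$, and set
\[
X(A)=\cc A\Big((1-\eta)^{-2}\max_{A^+}V^2+C\varrho(A)^2\max_{A^+}V|PV-V|\Big).
\]
If $C=C(d)$ is large enough, then $\cc{A_1\cup\dots\cup A_N}\le\EE(V)+\sum_iX(A_i)$ for all finite sets $A_1,\dots,A_N$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $g_i=\min(1,h_{A_i}/(1-\eta))$. This function equals $1$ at distance at least $\varrho(A_i)-1$ from $A_i$. Since $1-g_i\le1-h_{A_i}=Ge_{A_i}$, we have
\[
\EE(g_i)\le(1-\eta)^{-2}\cc{A_i}\qquad\text{and}\qquad\sum(1-g_i)\lesssim\varrho(A_i)^2\cc{A_i}.
\]
Let $g=\min_ig_i$. The capacity of the union is at most $\EE(Vg)$, and a summation by parts gives
\[
\EE(Vg)=\EE(V)+\sum(1-g^2)\,V\,(PV-V)+\frac1{2d}\sum_{\{x,y\}}V(x)V(y)\big(g(x)-g(y)\big)^2 .
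\]
It remains to use $1-g^2\le2\sum_i(1-g_i)$ and $(g(x)-g(y))^2\le\sum_i(g_i(x)-g_i(y))^2$.
\end{proof}

\section{The variational problem}\label{sec:var}

In this section $\tau$ is any small positive number. Let $\mu=2d\lambda_d$ and $m=b^2\omega/(2\mu)$. Let $\cU$ be the set of nonnegative $U\in H^1(\R^d)$ with $\int U^2=m$, and let $\cV$ be the set of Lipschitz functions $V:\R^d\to[0,1]$ which tend to $1$ at infinity. Define
\[
\DD(U)=\frac1{b\omega}\int|\nabla U|^2,\qquad\WW_\tau(U,V)=\frac b{\omega\tau^4}\int U^2V^2 .
\]
The constants are chosen so that, when $U\in\cU$ and $\tau$ is given by~\eqref{eq:tau}, the dilated functions $U_\rho=U(\cdot/\rho)$ and $V_\rho=V(\cdot/\rho)$ satisfy
\begin{equation}\label{eq:scale}
\int U_\rho^2=\frac nu,\qquad\frac1{2d}\int|\nabla U_\rho|^2=K\DD(U),\qquad u\gamma\int U_\rho^2V_\rho^2=K\WW_\tau(U,V).
\end{equation}
Let $\Phi=\sqrt m\,\Phi_1$. Then $\DD(\Phi)=b/2$. Rellich's identity gives $|\nabla\Phi|=b$ on the unit sphere, and hence $\int\Phi=b\omega/\mu=2m/b$.

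We write $r(\Omega)$ for the radius of a ball with the same volume as $\Omega$. For $U\in H^1$, $V\in\cV$ and $0<t<1$, the Faber--Krahn and isocapacitary inequalities read
\begin{equation}\label{eq:FK}
\DD(U)\ge\frac b{2\,r(\{U\neq0\})^2}\cdot\frac1m\int U^2,\qquad\DD(V\vee t)\ge(1-t)^2\,r(\{V<t\})^b .
\end{equation}
We will also use that
\begin{equation}\label{eq:min}
\frac b{2r^2}+r^b\ge\frac d2+c\min\big(1,(r-1)^2\big).
\end{equation}

\subsection{A rough estimate}

\begin{lemma}\label{lem:rough}
There are positive constants $\Gamma,c,C$, depending only on $d$, such that the following holds. Let $U\in\cU$, $0<T\le c$, and $\Omega\subset\R^d$ with $r=r(\Omega)\le5d$. Assume that
\[
E:=\DD(U)+\Gamma T^{-2}\int_{\Omega^c}(U\wedge T)^2\le d .
\]
Then $\int(U\wedge T)^2\le CT^2$, and with $r_1=r(\{U>T\})$,
\[
E\ge\frac b{2r^2}+c\,|r_1-r|-CT .
\]
\end{lemma}

\begin{proof}[\bf Proof]
Take $\Gamma\ge1$. The first claim is then clear, and it gives $r_1\le C$. We have
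\begin{equation}\label{eq:mass}
\int(U-T)_+^2=m-2T\int(U-T)_+-\int(U\wedge T)^2\ge m-CT .
\end{equation}
Applying~\eqref{eq:FK} to $(U-T)_+$, we first get a lower bound on $r_1$ which does not depend on $\Gamma$, and then
\[
d\ge E\ge\frac b{2r_1^2}+\Gamma\,\frac\omega d\,(r_1^d-r^d)_+-CT .
\]
For $\Gamma$ large this forces $r\ge r_1/2$. If $r_1\le r$, the claim follows from the first term. If $r_1>r$, it follows from the second one, again for $\Gamma$ large.
\end{proof}

For a bounded function $\phi\ge0$ on $\R^d$ and for $r\ge0$, define
\[
\Lambda_\tau(\phi)=\inf_{U\in\cU}\big(\DD(U)+\WW_\tau(U,\phi)\big),\qquad\beta(r)=\min\Big(\frac b{2r^2},\,d\Big).
\]
Note that $\beta(r)$ is a Lipschitz function of $r^d$. Let $a>0$. Lemma~\ref{lem:rough} with $T=C\tau/a$ shows that, for $\tau$ small,
\begin{equation}\label{eq:rough}
\Lambda_\tau(\phi)\ge\beta(r)-C_a\tau\qquad\text{if}\quad r:=r(\{\phi<a\tau\})\le5d .
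\end{equation}

\subsection{On the boundary layer}

The choice $f(y)=y$, $g(y)=l-y$ in~\eqref{eq:kappa} gives the value $l-l^5/30$. Taking $l^4=6$ shows that $\kappa>5/4$.

\begin{lemma}\label{lem:trial}
Let $\kappa'<\kappa$. For $\tau$ small there are $U\in\cU$ and $V\in\cV$ with
\[
\DD(U)+\DD(V)+\WW_\tau(U,V)\le\frac d2-\kappa'\tau .
\]
They have the following properties, with $C=C_{\kappa'}$. Both are $C$-Lipschitz and of class $C^{1,1}$. We have $U(x)=0$ for $|x|\ge1$, and $V(x)=0$ for $|x|\le1-C\tau$. The second derivatives are bounded by $C/\tau$ in the shell $1-C\tau\le|x|\le1$, and by $C$ elsewhere. Outside the unit ball, $1-V$ is a multiple of $|x|^{-b}$.
\end{lemma}

\begin{proof}[\bf Proof]
Take $(l,f,g)$ whose value in~\eqref{eq:kappa} exceeds $\kappa'$. Extend the pair by $f=0$, $g'=-1$ to the left, and by $f'=1$, $g=0$ to the right. The value equals
\[
\int_0^l\big(1-(f'-1)^2-(g'+1)^2-f^2g^2\big),
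\]
so it does not change when the interval is enlarged. After mollifying and translating, we may therefore assume that the extensions are smooth on $\R$.

Let $\Theta=\Phi$ in the unit ball and $\Theta(x)=|x|^{-b}-1$ outside. This is a $C^{1,1}$ function. Set $U_0=\tau f(\Theta/\tau)$ and $V_0=\tau g(\Theta/\tau)$. On the shell $\{0<\Theta<l\tau\}$ we have $|\nabla\Theta|=b+O(\tau)$, and the change of variable $y=\Theta/\tau$ gives
\[
\DD(U_0)+\DD(V_0)+\WW_\tau(U_0,V_0)=\frac d2+\tau\int_0^l(f'^2+g'^2+f^2g^2-1)+O(\tau^2).
\]
Moreover $V_0$ tends to $1+g(0)\tau$ at infinity, and
\[
\int U_0^2=m+2(f(l)-l)\,\tau\int\Phi+O(\tau^2).
\]
We obtain $U$ and $V$ by multiplying $U_0$ and $V_0$ by the appropriate constants. This lowers the energy by $2(f(l)-l)\tau+2g(0)\tau+O(\tau^2)$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:sharp}
The constant $\kappa$ is finite. For every large enough $M$, with $T=M\tau$, we have as $\tau\to0$, uniformly in $U\in\cU$ and $V\in\cV$,
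\[
I:=\DD(U)+\DD(V)+\WW_\tau(U\wedge T,V\wedge T)\ge\frac d2-\Big(\kappa+\frac CM+o(1)\Big)\tau .
\]
\end{lemma}

\begin{proof}[\bf Proof]
We may assume $I\le d/2$. Replace $U$ and $1-V$ by their symmetric decreasing rearrangements. This does not increase $I$, by the P\'olya--Szeg\H o inequality, and by the Hardy--Littlewood inequality applied to $(U\wedge T)^2$ and $T^2-(V\wedge T)^2$. So $\{U>T\}$ and $\{V<T\}$ are centred balls, with radii $r_1$ and $r_2$.

We apply Lemma~\ref{lem:rough} with $\Omega=\{V<T\}$, which is allowed when $bM^4\ge\omega\Gamma$. Together with~\eqref{eq:FK} it gives
\[
\frac d2\ge I\ge\frac b{2r_2^2}+r_2^b+c\,|r_1-r_2|-CT .
\]
By~\eqref{eq:min} we get $I\ge d/2-CM\tau$, and so $\kappa<\infty$ by Lemma~\ref{lem:trial}. We also get $|r_1-r_2|\le CT$ and $r_2\to1$, and hence $\DD(U)\le b/2+o(1)$. Since the principal eigenvalue is simple, $(U-T)_+$ converges to $\Phi$ in $L^2$, and $\int(U-T)_+\to2m/b$. Now the identity in~\eqref{eq:mass} and~\eqref{eq:FK} yield
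\begin{align*}
\DD((U-T)_+)+\DD(V\vee T)&\ge\frac b{2r_1^2}+r_2^b-4T-o(\tau)\\
&\ge\frac d2+b(r_2-r_1)-4T-o(\tau).
\end{align*}
In the remaining part of $I$ we use the variable $y=b(r_2-|x|)/\tau$. Write $U\wedge T=\tau f(y)$, $V\wedge T=\tau g(y)$ and $l=b(r_2-r_1)/\tau$, so that $|l|\le CM$. We obtain
\begin{equation}\label{eq:layer}
0\ge\frac{I-d/2}\tau\ge l-4M+(1-o(1))\int_{-M^2}^{M^2}(f'^2+g'^2+f^2g^2)-o(1).
\end{equation}
In particular the integral is at most $CM$. As $f(l)=M$, the Cauchy--Schwarz inequality gives $f\ge M/2$ on $[l-cM,l]$. On this interval $g\ge g(l)$, and therefore $g(l)\le C/M$. In the same way $f(0)\le C/M$. Since $f$ is nondecreasing, $l>0$. The pair $(f-f(0),g-g(l))$ on $[0,l]$ is admissible in~\eqref{eq:kappa}, so
\[
4M-\frac CM-l-\int_0^l(f'^2+g'^2+f^2g^2)\le\kappa .
\]
Inserting this in~\eqref{eq:layer} finishes the proof.
\end{proof}

\section{Lower bound}\label{sec:low}

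We first record that
\begin{equation}\label{eq:L2}
\bE\big[\cc{\RR_s}^2\big]^{1/2}\lesssim\sqrt s\ \ (d=3),\qquad\frac s{\log s}\ \ (d=4),\qquad s\ \ (d\ge5).
\end{equation}
For $d=3$ one bounds the capacity by a multiple of the radius, and for $d\ge5$ by the volume. For $d=4$ one cuts the walk into about $\sqrt s$ pieces of length $[\sqrt s]$. By subadditivity and~\eqref{eq:mean}, the capacity is at most a sum of independent terms, with mean $O(s/\log s)$ and variance $O(s^{3/2})$.

\begin{proof}[\bf Proof of the lower bounds in Theorem~\ref{thm:free}]
Assume first that $d\ge4$. Fix $1<\kappa'<\kappa$; constants in this proof may depend on $\kappa'$. Take the functions of Lemma~\ref{lem:trial}, dilate them by $\rho$, restrict them to $\Z^d$, and call them again $U$ and $V$. Comparing sums with integrals, and using~\eqref{eq:scale} and $\rho\tau\to\infty$, we get
\begin{equation}\label{eq:trial}
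\|U\|_2^2=\big(1+O(\rho^{-1})\big)\frac nu,\qquad\EE(U)+\EE(V)+u\gamma\sum U^2V^2\le K\Big(\frac d2-\kappa'\tau+o(\tau)\Big).
\end{equation}
Also $\sum U^2V^2\lesssim\rho^d\tau^5$ and $u\gamma\rho^d\tau^5\asymp K\tau$.

Fix $\eta,\delta\in(0,1/2)$, set $s=[(\delta\rho\tau)^2]$, and let $X$ be as in Lemma~\ref{lem:upcap}. The kernel
\[
k(x,y)=\bE_x\big[e^{-uX(\RR_s)};\,S_s=y\big]
\]
is symmetric, by time reversal. Let $N$ be the smallest even integer with $Ns\ge n$. By Lemma~\ref{lem:upcap} and translation invariance of the capacity, $Z_n\ge e^{-u\EE(V)}\sum_yk^N(x,y)$ for every $x$. We have $\|U\|_1\|U\|_\infty\lesssim\|U\|_2^2$, so Jensen's inequality for the spectral measure of $k$ gives
\begin{equation}\label{eq:jensen}
Z_n\gtrsim e^{-u\EE(V)}\,\frac{\langle U,k^NU\rangle}{\|U\|_2^2}\ge e^{-u\EE(V)}\Big(\frac{\langle U,kU\rangle}{\|U\|_2^2}\Big)^N .
\end{equation}
Since $1-x^s\le s(1-x)$ on $[-1,1]$,
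\[
\langle U,kU\rangle\ge\|U\|_2^2-s\EE(U)-u\,\Xi,\qquad\Xi=\bE\Big[\sum_xU(x)\,U(x+S_s)\,X(x+\RR_s)\Big].
\]
To bound $\Xi$, let $\chi=\varrho(\RR_s)/(\rho\tau)$. At most $C\rho^d\tau(1+\chi)$ sites $x$ contribute to the sum. For each of them, all the values of $U$ and $V$ involved are at most $C\tau(1+\chi)$, and they differ from $U(x)$ and $V(x)$ by at most $C\tau\chi$. Moreover $V|PV-V|\le C\rho^{-2}$ everywhere. Hence
\[
\Xi\le(1-\eta)^{-2}\,\bE[\cc{\RR_s}]\sum U^2V^2+C\rho^d\tau^5\,\bE\big[\cc{\RR_s}\chi(1+\chi)^4\big].
\]
By Doob's inequality, $\chi(1+\chi)^4$ has $L^2$ norm at most $C_\eta\delta$. When $d=4$ we have $\log s\sim\log\rho$. Thus \eqref{eq:mean} and~\eqref{eq:L2} give
\begin{equation}\label{eq:need}
\bE[\cc{\RR_s}]\le(1+o(1))\,\gamma s,\qquad\bE\big[\cc{\RR_s}^2\big]^{1/2}\le C_1\gamma s,
\end{equation}
for a constant $C_1$. It follows that
\[
u\,\Xi/s\le u\gamma\sum U^2V^2+\big(C\eta+C_\eta C_1\delta+o(1)\big)K\tau .
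\]
In particular $(s\EE(U)+u\Xi)/\|U\|_2^2=O(\tau^2)$, and we can expand the logarithm of~\eqref{eq:jensen}. With~\eqref{eq:trial}, we find
\begin{equation}\label{eq:low}
\log Z_n\ge-\frac d2\,uK+\big(\kappa'-C\eta-C_\eta C_1\delta-o(1)\big)\,uK\tau .
\end{equation}
We conclude by letting $\delta\to0$, then $\eta\to0$, and then $\kappa'\to\kappa$.

For $d=3$ we run the same argument with $\gamma=R\rho^{-2/3}$, where $R$ is a large constant, and with the corresponding value of $\tau$ in~\eqref{eq:tau}. The constants $C$ and $C_\eta$ in~\eqref{eq:low} do not depend on $R$. Fix $\eta$ and $\delta$ such that $\kappa'-C\eta-C_\eta\delta>1$. Since $\gamma\sqrt s\asymp\delta R^{3/4}$, the bound~\eqref{eq:L2} shows that \eqref{eq:need} holds with $C_1=1$ when $R$ is large. This choice of $\gamma$ only divides $\tau$ by $R^{1/4}$, so \eqref{eq:low} gives the result.
\end{proof}

In particular, for all $d\ge3$ and $n$ large,
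\begin{equation}\label{eq:Zlow}
Z_n\ge e^{-duK/2}.
\end{equation}

\section{Upper bound}\label{sec:up}

Throughout this section, $M$ is an integer larger than some $M_0(d,u)$, and
\[
0<\delta\le M^{-3},\qquad\ell=[\delta\rho\tau],\qquad T=M\tau,\qquad\bar v=u\gamma T^2 .
\]
The functions $\psi_A$ and the dense blocks refer to these values of $\ell$ and $M$. By~\eqref{eq:tau},
\begin{equation}\label{eq:vbar}
\bar v\,\ell^2\lesssim M^2\delta^2\le M^{-4},\qquad 1/n\le\bar v=o(\tau).
\end{equation}

\subsection{On the local term}

A \emph{weight} is a function $\phi:\Z^d\to\{0\}\cup[\tau/M,T]$ which is constant on each block. We set
\[
\phi_*(x)=\min\{\phi(y):\ \|y-x\|_\infty\le2\ell\},
\]
and we identify $\phi_*$ with the function $y\mapsto\phi_*([\rho y])$ on $\R^d$. A set $A$ is \emph{compatible} with $\phi$ if $\phi\le\psi_A$, and $\phi$ vanishes on all blocks which are dense for $A$.

\begin{proposition}\label{prop:weight}
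There is $C_0=C_0(d,u)$ such that, with $\tau'=(1+C_0/M)\tau$ and uniformly over weights $\phi$,
\[
\bE\Big[e^{-u\left(\cc{\RR_n}-\EE(\psi_{\RR_n})\right)};\ \RR_n\text{ is compatible with }\phi\Big]\le\exp\Big(-uK\big(\Lambda_{\tau'}(\phi_*)\wedge d-o(\tau)\big)\Big).
\]
\end{proposition}

We begin by showing that deleting a sparse set hardly affects the capacity of a short piece of the walk. Let $s=[\ell^2/M^2]$, and let $\sigma$ be the minimum of $s$ and the exit time from $S_0+[-\ell,\ell]^d$.

\begin{lemma}\label{lem:piece}
If $W\subset\Z^d$ has at most $4^dM^{-2d}\ell^d$ sites in $[-\ell,\ell]^d$, then
\[
\bE\big[\cc{\RR_{\sigma-1}\setminus W}\wedge M\gamma s\big]\ge(1-C/M)\,\gamma s .
\]
\end{lemma}

\begin{proof}[\bf Proof]
Let $N$ be the number of times $j<\sigma$ with $S_j\notin W$. We have $\bP(\sigma<s)\le M^{-2}$, and the sum of $G(0,\cdot)$ over any $k$ sites is $O(k^{2/d})$. Therefore $\bE[N]\ge(1-C/M)s$.

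For $d\ge5$ the truncation has no effect. The claim then follows from~\eqref{eq:mean} and
\[
\cc{\RR_{\sigma-1}\setminus W}\ge\cc{\RR_{s-1}}-(s-N).
\]
For $d=3,4$, let $H=\sum_{i,j<s}G(S_i,S_j)$. The capacity of a set is at least the inverse of the energy of any probability measure on it, so $\cc{\RR_{\sigma-1}\setminus W}\ge N^2/H$. Using $N\le s$ and the Cauchy--Schwarz inequality, we see that the expectation in the statement is at least
\[
\bE\Big[\frac{N^2}{H+s/(M\gamma)}\Big]\ge\frac{\bE[N]^2}{\bE[H]+s/(M\gamma)} .
\]
For $d=4$, the local central limit theorem gives $\bE[H]\sim\frac8{\pi^2}s\log s\sim s/\gamma$. For $d=3$ it gives $\bE[H]\le Cs^{3/2}\le C\delta s/\gamma\le s/\gamma$. This proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:weight}]
For a finite set $A$, define
\[
\CC(A)=\min\big\{\EE(f)+\ell^{-2}\|f\|_2^2:\ f\in\ell^2,\ f\ge\phi\text{ on }A\big\},
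\]
and call $f_A$ the minimiser. If $\phi\le\psi_A$, then $\xi_A$ is admissible, and \eqref{eq:dec} gives
\begin{equation}\label{eq:C1}
\cc A-\EE(\psi_A)\ge\CC(A).
\end{equation}
By truncation $0\le f_A\le T$. Also $Pf_A=(1+\ell^{-2})f_A$ off $A$, and hence $f_A\le Tq_A$. If $A\subset A'$, then $f_{A'}$ belongs to the convex set whose element of minimal norm is $f_A$. Thus
\begin{equation}\label{eq:C2}
\CC(A')-\CC(A)\ge\EE(f_{A'}-f_A).
\end{equation}

\emph{Step 1: a test function.} Let $v=(1-C_2/M)\,u\gamma\,\phi_*^2\le\bar v$, with $C_2$ to be chosen, and set
\[
\lambda=\inf_{\|f\|_2=1}\Big(\EE(f)+\sum vf^2\Big)\in[0,\bar v],\qquad\lambda'=(1-\bar v)\lambda-\frac1n .
\]
The operator $e^{-v/2}Pe^{-v/2}$ has a nonnegative symmetric kernel. Its norm on $\ell^2$ is therefore the supremum of $(1-\EE(f))/\sum e^vf^2$ over $\|f\|_2=1$, which is at most $e^{-(1-\bar v)\lambda}$. So the $k$-th term of
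\[
F(x)=\sum_{k\ge0}\bE_x\Big[\exp\Big(\lambda'k-\sum_{j<k}v(S_j)\Big)\Big]
\]
lies between $e^{-2\bar vk}$ and $C(k+1)^{d/2}e^{-k/n}$. We deduce that $1\le1/(2\bar v)\le F\le n^C$. Moreover
\begin{equation}\label{eq:F}
F=1+e^{\lambda'-v}PF,
\end{equation}
and so $|PF-F|\le C\bar vF$. By Lemma~\ref{lem:grad} and~\eqref{eq:vbar}, the variable $\Theta=e^{\lambda'\sigma}F(S_\sigma)/F(S_0)$ always lies in $[e^{-1/M},e^{1/M}]$.

\emph{Step 2: one piece of the walk.} Let $A$ be a finite set such that $\phi$ vanishes on its dense blocks. We claim that for every $x$,
\begin{equation}\label{eq:step}
\bE_x\big[\Theta\,e^{-X}\big]\le1,\qquad\text{where}\quad X=u\big(\CC(A\cup\RR_\sigma)-\CC(A)\big)\ge0 .
\end{equation}
Let $a$ be the minimum of $\phi$ on $x+[-\ell,\ell]^d$, and let $y=(1-C_2/M)\,u\gamma a^2s$. Then $\sum_{j<\sigma}v(S_j)\le y$. By~\eqref{eq:F} and optional stopping, $\bE_x[\Theta]\le e^y$. This proves~\eqref{eq:step} if $a=0$.

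If $a>0$, then $a\ge\tau/M$, and no block meeting $x+[-\ell,\ell]^d$ is dense. So Lemma~\ref{lem:piece} applies, around $x$, to $W=\{q_A>M^{-3}\}$. Off $W$ we have $f_A\le TM^{-3}\le a/M$. Hence $f_{A\cup\RR_\sigma}-f_A\ge(1-1/M)a$ on $\RR_{\sigma-1}\setminus W$. By~\eqref{eq:C2} and Dirichlet's principle,
\[
X\ge u(1-1/M)^2a^2\big(\cc{\RR_{\sigma-1}\setminus W}\wedge M\gamma s\big).
\]
The right-hand side is at most $M\bar vs\le1/M$, so the lemma gives $\bE_x[1-e^{-X}]\ge(1-C/M)\,u\gamma a^2s$. If $C_2$ is large enough, it follows that $\bE_x[\Theta(1-e^{-X})]\ge y\,\bE_x[\Theta]$. Then $\bE_x[\Theta e^{-X}]\le e^{-y}\,\bE_x[\Theta]\le1$, as claimed.

\emph{Step 3: iteration.} Let $0=\sigma_0<\sigma_1<\dots$ be the iterates of the stopping time $\sigma$. Let $O_k$ be the event that $\phi$ vanishes on the dense blocks of $\RR_k$. These events decrease with $k$. By~\eqref{eq:step}, the sequence
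\[
\1(O_{\sigma_i})\,\exp\big(\lambda'\sigma_i-u\,\CC(\RR_{\sigma_i})\big)\,F(S_{\sigma_i}),\qquad i\ge0,
\]
is a supermartingale. We stop it at the first $i$ such that $\sigma_i>n-s$, for which $\sigma_i\le n$. Using~\eqref{eq:C1} and the monotonicity of $\CC$, we conclude that the expectation in the proposition is at most $n^Ce^{-(1-\bar v)n\lambda}$.

\emph{Step 4: passage to the continuum.} Recall that $\bar v=o(\tau)$ and $\log n=o(K\tau)$. If $n\lambda\ge duK$, we are done. Otherwise, take $f\ge0$ with $\|f\|_2^2=n/u$ such that $\EE(f)+\sum vf^2$ is arbitrarily close to $n\lambda/u$, and in particular $\EE(f)\le dK$. By~\eqref{eq:interp}, we have $\int\bar f^2=(1+O(\rho^{-2}))n/u$ and
\[
\int v([y])\,\bar f(y)^2\,dy\le(1+1/M)\sum vf^2+CM\bar v\,\EE(f).
\]
After normalising $\bar f(\rho\,\cdot)$ and using~\eqref{eq:scale}, we get $n\lambda\ge uK(\Lambda_{\tau'}(\phi_*)-o(\tau))$ for a suitable $C_0$.
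\end{proof}

\subsection{On the number of weights}

Let $\cA$ be the set of possible values $A$ of $\RR_n$ with $\cc A\le dK$. By~\eqref{eq:Zlow}, $\Q_n(\RR_n\in\cA)\to1$. For $A\in\cA$ and $t\le1/4$, let $r_A(t)$ be the radius of a ball of volume $\rho^{-d}\,\#\{\psi_A<t\}$. By~\eqref{eq:lip}, the unit cubes at the sites of $\{\psi_A<t\}$ are contained in $\{\bar\psi_A<2t\}$. So \eqref{eq:dec} and~\eqref{eq:FK} give
\begin{equation}\label{eq:iso}
(1-2t)^2\,r_A(t)^b\le\EE(\psi_A)/K\le d,
\end{equation}
and in particular $r_A(t)\le4d$. We define the \emph{excess} $L_A(a)$ at level $a>0$ by
\[
\beta\big(r_A(a\tau)\big)+\frac{\EE(\psi_A)}K=\frac d2+L_A(a)\,\tau .
\]
It is nonincreasing in $a$, and at most $2d/\tau$. If $L\ge2$ and $L_A(a)\le L$, then
\begin{equation}\label{eq:vol}
\#\{a\tau\le\psi_A<t\}\le C\rho^d(t+L\tau)\qquad\text{for all }a\tau\le t\le1/4 .
\end{equation}
Indeed, this is trivial when $L\tau\ge1$. Otherwise $\beta(r_A(a\tau))<d$, and then \eqref{eq:min} and~\eqref{eq:iso} give $r_A(t)^b-r_A(a\tau)^b\le L\tau+Ct$.

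Entropy will be measured in units of $\NN=K/(\tau\ell^{d-2})$. One checks from~\eqref{eq:tau} that
\begin{equation}\label{eq:N}
\NN\ell^d\asymp\delta^2\tau\rho^d,\qquad\NN\le C_\delta K\tau\ \text{ if }d=3,\qquad\NN=o(K\tau)\ \text{ if }d\ge4 .
\end{equation}
The point of the next lemma is that its last bound has no factor $\log n$.

\begin{lemma}\label{lem:code}
Let $1/M\le a<a'\le M$, with $\Delta=a'-a\le1$, and let $L\ge2$. To each $A\in\cA$ with $L_A(a)\le L$ one can associate a union of blocks $D$ such that:

\noindent{\rm(i)} $D\subset\{\psi_A\ge a\tau\}$, and $D$ contains no dense block;

\noindent{\rm(ii)} at most $C_M\Delta^{-d}\NN\ell^d$ sites of $\{\psi_A\ge a'\tau\}$ are within $\|\cdot\|_\infty$-distance $2\ell$ of $D^c$;

\noindent{\rm(iii)} as $A$ varies, $D$ takes at most $\exp(C_{M,\delta}\,\Delta^{-d}\NN\log L)$ values.
\end{lemma}

\begin{proof}[\bf Proof]
Take a cube $[-2^j\ell,2^j\ell)^d$ with $n^2\le2^j\ell<2n^2$, and subdivide it dyadically down to blocks. Outside this cube $q_A\le1-h_A\le C/n$, so there $\psi_A\ge1/2$ and no block is dense. Call a site \emph{high} if $\psi_A\ge(a+\Delta/2)\tau$. Call it \emph{forbidden} if $\psi_A<a\tau$, or if it lies in a dense block. A dyadic cube is \emph{marked} if it contains both a high site and a forbidden site. The marked cubes form a tree.

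Let $D$ be the union of the exterior of the initial cube and of those maximal unmarked cubes which contain a high site. Then $D$ has no forbidden site, which is (i).

Let $N_k$ be the number of marked cubes of side $2^k\ell$. Such a cube contains a high site. It also contains a site with $\psi_A<a\tau$, or a dense block which meets $\{\psi_A\ge a\tau\}$. So Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:Nk}
N_k\le C_M\Delta^{-d}\NN .
\end{equation}
A site counted in (ii) is within distance $2\ell$ of a marked block, or of a site which is not high. Hence (ii) follows from~\eqref{eq:Nk} with $k=0$, and from Lemma~\ref{lem:count}(i) for the cubes of side $5\ell$ centred at the blocks.

We now improve~\eqref{eq:Nk} for large $k$. Let $t=\min(2^kT,1/8)$. Let $Q$ be a marked cube of side $2^k\ell$, and $Q'$ the concentric cube three times as large. One of the following cases occurs.
\begin{itemize}
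\item We have $\psi_A>t$ on $Q$. Then $Q$ contains a dense block. By Lemma~\ref{lem:count}(ii), there are at most $C_M\NN\tau/t$ such cubes.
\item The cube $Q'$ meets both $\{\psi_A\le t\}$ and $\{\psi_A\ge2t\}$. By Lemma~\ref{lem:count}(i), there are at most $C\NN\tau/t$ such cubes.
\item We have $\psi_A<2t$ on $Q'$. Let $x\in Q$ be high. Let $\pi$ be the exit distribution from $B(x,R)$ of a walk started at $x$, where $R$ is uniform on $[2^{k-2}\ell,2^{k-1}\ell]$. Then $\pi\le C(2^k\ell)^{-d}\1_{Q'}$. Since $\psi_A$ is subharmonic,
\[
(a+\Delta/2)\tau\le\psi_A(x)\le a\tau+2t\,\pi(\psi_A\ge a\tau).
\]
Thus $Q'$ contains at least $c\Delta(\tau/t)(2^k\ell)^d$ sites of $\{a\tau\le\psi_A<2t\}$. By~\eqref{eq:vol} and~\eqref{eq:N}, there are at most $C_{M,\delta}\,\Delta^{-1}L\,2^{k(2-d)}\NN$ such cubes.
\end{itemize}
Combining this with~\eqref{eq:Nk}, we obtain
\[
N_k\le C_{M,\delta}\,\Delta^{-d}\NN\big(\min(1,L2^{-k})+\tau\big).
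\]
There are $O(\log n)$ values of $k$, and $\tau\log n\to0$. Hence $\sum_kN_k\le C_{M,\delta}\,\Delta^{-d}\NN\log L$. Finally, $D$ is determined by exploring the tree from its root, and recording for each cube encountered whether it is marked, kept or discarded. This takes at most $1+2^d\sum_kN_k$ ternary symbols, which proves (iii).
\end{proof}

\subsection{Boundedness of the excess}

By Lemma~\ref{lem:code}, the entropy at one level is logarithmic in the excess at a slightly lower level. On the other hand, the energy is linear in the excess. We now play these two facts against each other.

\begin{proposition}\label{prop:excess}
There is $L_0=L_0(M,\delta)\ge2$ such that, with $\cA_0=\{A\in\cA:L_A(2/M)\le L_0\}$, we have $\Q_n(\RR_n\in\cA_0)\to1$.
\end{proposition}

\begin{proof}[\bf Proof]
Constants in this proof may depend on $M$ and $\delta$. Set $a_j=(1+2^{-j})/M$ and $L_j=L_0^{2^j}$. For $A\in\cA\setminus\cA_0$, there is a largest $j\ge0$ with $L_A(a_j)>L_j$, and we say that $A$ has type $j$. Then
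\[
L_A(a_{j+1})\le L_j^2\qquad\text{and}\qquad2^j\lesssim\log n,
\]
the latter because $L_j\le2d/\tau$. Apply Lemma~\ref{lem:code} with $(a,a',L)=(a_{j+1},a_j,L_j^2)$, and let $\phi=(\tau/M)\1_D$. The set $A$ is compatible with this weight. By (ii) and~\eqref{eq:N},
\[
\#\{\phi_*=0\}\le\#\{\psi_A<a_j\tau\}+C2^{jd}\tau\rho^d,
\]
where the last term is $o(\rho^d)$. So~\eqref{eq:rough} applies, and gives
\[
\Lambda_{\tau'}(\phi_*)\wedge d+\frac{\EE(\psi_A)}K\ge\beta\big(r_A(a_j\tau)\big)+\frac{\EE(\psi_A)}K-C2^{jd}\tau\ge\frac d2+(L_j-C2^{jd})\tau .
\]
By (iii) and~\eqref{eq:N}, at most $\exp(C2^{jd}K\tau\log L_j)$ weights occur for sets of type $j$. Summing the bound of Proposition~\ref{prop:weight} over them, and using~\eqref{eq:Zlow}, we get
\[
\Q_n(\RR_n\text{ has type }j)\le\exp\Big(-uK\tau\big(L_j-C2^{jd}\log L_j\big)\Big).
\]
If $L_0$ is large enough, the right-hand side is at most $\exp(-uK\tau L_j/2)$ for every $j$. The sum over $j$ tends to zero.
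\end{proof}

\begin{proof}[\bf Proof of the upper bounds in Theorem~\ref{thm:free}]
By Proposition~\ref{prop:excess}, it suffices to bound the contribution of $\cA_0$ to $Z_n$. Let $A\in\cA_0$. For $2\le i<M^2$, let $D_i$ be the set given by Lemma~\ref{lem:code} with $(a,a',L)=(i/M,(i+1)/M,L_0)$. Define
\[
\phi=\max_i\ \frac{i\tau}M\,\1_{D_i}.
\]
The set $A$ is compatible with this weight, and at most $\exp(C_{M,\delta}\NN)$ weights occur. By (ii) and~\eqref{eq:N}, we have $\phi_*\ge\psi_A\wedge T-3\tau/M$ outside a set of at most $C_M\delta^2\tau\rho^d$ sites. Now set
\[
V(y)=\frac{\big(\bar\psi_A(\rho y)-4\tau/M\big)_+}{1-4\tau/M}.
\]
Then $V\in\cV$ and $\DD(V)\le\EE(\psi_A)/K+C\tau/M$. By~\eqref{eq:lip}, we have $V\wedge T\le(1+1/M)\phi_*$ outside a subset of $\R^d$ of volume at most $C_M\delta^2\tau$. Let $\tau''=(1+1/M)\tau'$. It follows that for every $U\in\cU$,
\[
\WW_{\tau''}(U\wedge T,V\wedge T)\le\WW_{\tau'}(U,\phi_*)+C_M\delta^2\tau .
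\]
We apply Lemma~\ref{lem:sharp}, with $\tau''$ and $T/\tau''$ in place of $\tau$ and $M$, and obtain
\[
\Lambda_{\tau'}(\phi_*)\wedge d+\frac{\EE(\psi_A)}K\ge\frac d2-\Big(\kappa+\frac CM+C_M\delta^2+o(1)\Big)\tau .
\]
Summing the bound of Proposition~\ref{prop:weight} over the weights, we arrive at
\[
\log Z_n\le-\frac d2\,uK+\Big(\kappa+\frac CM+C_M\delta^2+o(1)\Big)uK\tau+C_{M,\delta}\,\NN .
\]
For $d=3$, we fix $M$ and $\delta$ and use $\NN\le C_\delta K\tau$. For $d\ge4$ we have $\NN=o(K\tau)$, and we let $n\to\infty$, then $\delta\to0$, and then $M\to\infty$.
\end{proof}

\section{Confinement in a ball}\label{sec:ball}

We will need the stability of the isocapacitary inequality, which we recall first. For an open set $\Omega\subset\R^d$, let $\mathrm{cap}(\Omega)$ be the infimum of $\int|\nabla f|^2$ over functions $f\in L^{2d/(d-2)}$ with $f\ge1$ on $\Omega$.

\begin{theorem}[Fusco, Maggi and Pratelli~\cite{FMP}]\label{thm:FMP}
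Let $\Omega\subset\R^d$ be open with finite volume, and let $B$ be a ball of the same volume. Then
\[
\min_{z\in\R^d}\Big(\frac{|\Omega\,\triangle\,(z+B)|}{|B|}\Big)^4\le C\Big(\frac{\mathrm{cap}(\Omega)}{\mathrm{cap}(B)}-1\Big).
\]
\end{theorem}

\begin{proof}[\bf Proof of Theorem~\ref{thm:ball}]
Fix $M$ and $\delta$ as in Section~\ref{sec:up}, and set $\eta=\rho^{-1/(80d^2)}$ and $t=\eta^{8d}$. Note that $\sqrt\tau\le t$.

\emph{Step 1: the escape probability.} Let $A\in\cA_0$. The definition of the excess, together with~\eqref{eq:min} and~\eqref{eq:iso}, gives
\begin{equation}\label{eq:near}
r_A(2\tau/M)=1+O(\sqrt\tau),\qquad\cc A\ge\EE(\psi_A)=\big(1+O(\sqrt\tau)\big)K .
\end{equation}
So the open set $\Omega=\{\bar\psi_A<2t\}$ has volume at least $(1-Ct)|B(0,\rho)|$. Testing with $(1-\bar\psi_A)/(1-2t)$ shows that its capacity is at most $(1+Ct)\,\mathrm{cap}(B(0,\rho))$. By Theorem~\ref{thm:FMP}, there is $z=z(A)\in\Z^d$ with $|\Omega\,\triangle\,B(z,\rho)|\le Ct^{1/4}\rho^d$. Moreover, by~\eqref{eq:psi}, $\psi_A-h_A$ exceeds $t/2$ on at most $2\ell^2\cc A/t\le Ct\rho^d$ sites. Hence
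\begin{equation}\label{eq:hole}
\#\big(\{h_A<t/2\}\setminus B(z,\rho)\big)\le C\eta^{2d}\rho^d .
\end{equation}

\emph{Step 2: the interlacement outside the ball.} Let $\widehat\Q_n$ be the joint law of the walk and of an independent interlacement $\II$, conditioned on $\RR_n\cap\II=\varnothing$. Its first marginal is $\Q_n$. For a finite set $W\subset\{h_A\ge t/2\}$, we have
\[
\cc{A\cup W}-\cc A=\EE(h_A-h_{A\cup W})\ge\frac{t^2}4\,\cc W ,
\]
and therefore
\[
\widehat\Q_n\big(W\cap\II=\varnothing\mid\RR_n=A\big)\le e^{-ut^2\cc W/4}.
\]
Partition $\Z^d$ into boxes of side $\ell_0=[t^{-3}]$. Call a box \emph{exposed} if $h_{\RR_n}\ge t/2$ on at least half of its sites. These sites form a set of capacity at least $c\ell_0^{d-2}$, so an exposed box misses $\II$ with conditional probability at most $e^{-c/t}$. Thus, with $\widehat\Q_n$-probability tending to one, $\RR_n\in\cA_0$ and $\II$ meets every exposed box in $[-2n,2n]^d$.

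On this event, let $z=z(\RR_n)$, and let $x\in[-n,n]^d$ satisfy $|x-z|\ge(1+2\eta)\rho$. Consider a function $f$ supported in $B(x,\eta\rho)\setminus\II$. It has a zero in every exposed box, so the sum of $f^2$ over these boxes is at most $C\ell_0^{d+1}\EE(f)\le C\rho\,\EE(f)$. By~\eqref{eq:hole}, the other boxes meeting $B(x,\eta\rho)$ have at most $C\eta^{2d}\rho^d$ sites in total. We treat them with the H\"older and Sobolev inequalities, and obtain
\[
\|f\|_2^2\le C\eta^4\rho^2\,\EE(f).
\]
Let $k_0=[\eta^3\rho^2]$. By this eigenvalue bound, a walk started at $x$ stays in $B(x,\eta\rho)\setminus\II$ for $k_0$ steps with probability at most $n^Ce^{-c/\eta}$. It leaves $B(x,\eta\rho)$ within $k_0$ steps with probability at most $Ce^{-c/\eta}$. Hence $x$ is \emph{deadly}, by which we mean that, given $\II$,
\[
\bP_x(\RR_{k_0}\cap\II=\varnothing)\le e^{-1/\sqrt\eta}.
\]

\emph{Step 3: the walk visits no deadly site.} Fix $\II$. Let $\Pi$ be the restriction of $P$ to $[-n,n]^d\setminus\II$, and let $\theta$ be its norm on $\ell^2$. Then $\Pi^k1\le n^C\theta^k$ for all $k$. If $x$ is deadly and $k\ge k_0$, then
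\[
\Pi^k1(x)\le e^{-1/\sqrt\eta}\,n^C\,\theta^{k-k_0}.
\]
By reversibility, $\bP(\RR_n\cap\II=\varnothing,\,S_k=x)\le\Pi^k1(x)\cdot\Pi^{n-k}1(x)$, and one of $k$ and $n-k$ is at least $k_0$. We sum over $k$ and over deadly $x$, and then average over $\II$. This gives
\[
Z_n\,\widehat\Q_n(\RR_n\text{ contains a deadly site})\le n^Ce^{-1/\sqrt\eta}\,\bE\big[\theta^{n-k_0}\big].
\]
By the Perron--Frobenius theorem $\theta^n\le\sum_x\Pi^n1(x)$, so translation invariance gives $\bE[\theta^n]\le(2n+1)^dZ_n$. By Jensen's inequality, $\bE[\theta^{n-k_0}]\le n^CZ_n^{1-k_0/n}$. Finally $Z_n^{-k_0/n}\le C$, by~\eqref{eq:Zlow}. So the above probability tends to zero, and with Step 2 we conclude that
\begin{equation}\label{eq:conf}
\Q_n\Big(\RR_n\in\cA_0,\ \RR_n\subset B\big(z(\RR_n),(1+2\eta)\rho\big)\Big)\longrightarrow1 .
\end{equation}

\emph{Step 4: the occupation measure.} By~\eqref{eq:Zlow} and~\eqref{eq:near}, on the event $\{\RR_n\in\cA_0\}$ we have
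\begin{equation}\label{eq:dens}
\frac{d\Q_n}{d\bP}\le\exp\Big(\frac b2\,uK+CK\sqrt\tau\Big)\le\exp\big(n\rho^{-2}(\lambda_d+C\eta)\big).
\end{equation}
Fix $z$ with $|z|\le2\rho$, and a $1$-Lipschitz function $F$ with $\int F\Phi_1^2=0$. Write $Y=\frac1n\sum_{k<n}F((S_k-z)/\rho)$. For $0\le p\le1$, the principal Dirichlet eigenvalue of $-\frac1{2d}\Delta-pF$ in the unit ball is at least $\lambda_d-Cp^2$, by the spectral gap. By~\eqref{eq:interp} and a dilation, the principal eigenvalue of $I-P-p\rho^{-2}F((\cdot-z)/\rho)$ in $B(z,(1+2\eta)\rho)$ is then at least $\rho^{-2}(\lambda_d-Cp^2-C\eta)$. Bounding the operator norm as in Step 1 of the proof of Proposition~\ref{prop:weight}, we get
\[
\bE\Big[e^{pn\rho^{-2}Y};\ \RR_n\subset B(z,(1+2\eta)\rho)\Big]\le n^C\exp\big(-n\rho^{-2}(\lambda_d-Cp^2-C\eta)\big).
\]
Take $p=c\eta^{1/3}$. By~\eqref{eq:dens}, the event in~\eqref{eq:conf} occurs together with $\{z(\RR_n)=z,\ Y\ge\eta^{1/3}\}$ with $\Q_n$-probability at most $\exp(-c\eta^{2/3}\rho^{d-2})$.

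The above functions $F$ admit a net for the uniform norm on $B(0,2)$, of mesh $\eta^{1/3}$ and with at most $\exp(C\eta^{-d})$ elements. A union bound over $z$ and over this net proves~\eqref{eq:profile}, with $C\eta^{1/3}$ on the right-hand side.

Finally, suppose that a point $y$ of the unit ball is at distance $r$ from $(\RR_n-z)/\rho$. Taking $F=(r-|\cdot-y|)_+$ gives $cr^{d+3}\le C\eta^{1/3}$, since $\Phi_1(x)\ge c(1-|x|)$. Together with~\eqref{eq:conf}, this bounds the Hausdorff distance and completes the proof.
\end{proof}

\section{Open Questions}\label{sec:open}

In dimension three, Theorem~\ref{thm:free} only gives the order of the second term. We conjecture that
\[
n^{-2/9}\Big(\log Z_n+\frac32\,uK_n\Big)
\]
converges. We do not expect the limit to be given by~\eqref{eq:kappa}. Indeed, a cube of side $\rho\tau$ in the boundary layer should be crossed by only a bounded number of excursions of the walk and of the interlacement. The constant should then come from a non-intersection problem for two families of Brownian paths.

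The exponent $\epsilon$ in Theorem~\ref{thm:ball} is far from optimal. Theorem~\ref{thm:free} suggests that the range sticks out of the best ball by $\rho\tau$, up to logarithmic factors. This would be $\rho^{2/3+o(1)}$ for $d=3$, and $\rho^{1/2+o(1)}$ for $d\ge4$.

Lastly, all our results are annealed. It would be interesting to know whether the walk also localises in a single ball when it is conditioned to avoid one typical realisation of the interlacement.

\begin{thebibliography}{99}

\bibitem{AO} A. Adhikari and I. Okada. Moderate deviations for the capacity of the random walk range in dimension four. arXiv:2310.07685.

\bibitem{AP} A. Adhikari and J. Park. Capacity of the range of random walk: moderate deviations in dimensions 4 and 5. arXiv:2507.05585.

\bibitem{AfS} A. Aftalion and C. Sourdis. Interface layer of a two-component Bose--Einstein condensate. \emph{Commun. Contemp. Math.} 19 (2017).

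\bibitem{AS} A. Asselah and B. Schapira. Deviations for the capacity of the range of a random walk. \emph{Electron. J. Probab.} 25 (2020), no.~154.

\bibitem{ASS} A. Asselah, B. Schapira and P. Sousi. Capacity of the range of random walk on $\Z^d$. \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem{ASS4} A. Asselah, B. Schapira and P. Sousi. Capacity of the range of random walk on $\Z^4$. \emph{Ann. Probab.} 47 (2019).

\bibitem{BLWZ} H. Berestycki, T.-C. Lin, J. Wei and C. Zhao. On phase-separation models: asymptotics and qualitative properties. \emph{Arch. Ration. Mech. Anal.} 208 (2013).

\bibitem{BC} N. Berestycki and R. Cerf. The random walk penalised by its range in dimensions $d\ge3$. \emph{Ann. H. Lebesgue} 4 (2021).

\bibitem{Bol} E. Bolthausen. Localization of a two-dimensional random walk with an attractive path interaction. \emph{Ann. Probab.} 22 (1994).

\bibitem{Bou} N. Bouchot. How thin does random interlacement have to be so that a random walk can see through it? arXiv:2505.15260.

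\bibitem{Chang} Y. Chang. Two observations on the capacity of the range of simple random walks on $\Z^3$ and $\Z^4$. \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{CM} D. Cioranescu and F. Murat. Un terme \'etrange venu d'ailleurs. In \emph{Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar}, vol.~II. Pitman, 1982.

\bibitem{DO} A. Dembo and I. Okada. Capacity of the range of random walk: the law of the iterated logarithm. \emph{Ann. Probab.} 52 (2024).

\bibitem{DFSX} J. Ding, R. Fukushima, R. Sun and C. Xu. Geometry of the random walk range conditioned on survival among Bernoulli obstacles. \emph{Probab. Theory Related Fields} 177 (2020).

\bibitem{DV} M. D. Donsker and S. R. S. Varadhan. On the number of distinct sites visited by a random walk. \emph{Comm. Pure Appl. Math.} 32 (1979).

\bibitem{Dys} F. J. Dyson. Ground-state energy of a hard-sphere gas. \emph{Phys. Rev.} 106 (1957).

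\bibitem{FMP} N. Fusco, F. Maggi and A. Pratelli. Stability estimates for certain Faber--Krahn, isocapacitary and Cheeger inequalities. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 8 (2009).

\bibitem{JO} N. Jain and S. Orey. On the range of random walk. \emph{Israel J. Math.} 6 (1968).

\bibitem{Law} G. F. Lawler. \emph{Intersections of random walks}. Birkh\"auser, 1991.

\bibitem{LSS} E. H. Lieb, R. Seiringer and J. P. Solovej. Ground-state energy of the low-density Fermi gas. \emph{Phys. Rev. A} 71 (2005).

\bibitem{Lub} T. C. Lubensky. Fluctuations in random walks with random traps. \emph{Phys. Rev. A} 30 (1984).

\bibitem{Pov} T. Povel. Confinement of Brownian motion among Poissonian obstacles in $\R^d$, $d\ge3$. \emph{Probab. Theory Related Fields} 114 (1999).

\bibitem{Sch} B. Schapira. Capacity of the range in dimension 5. \emph{Ann. Probab.} 48 (2020).

\bibitem{S91} A.-S. Sznitman. On the confinement property of two-dimensional Brownian motion among Poissonian obstacles. \emph{Comm. Pure Appl. Math.} 44 (1991).

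\bibitem{S10} A.-S. Sznitman. Vacant set of random interlacements and percolation. \emph{Ann. of Math.} 171 (2010).

\end{thebibliography}
\end{document}
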